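\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{classical}{Theorem}
\renewcommand{\theclassical}{\Alph{classical}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\uk}{\underline k}

\title[Brendle's Theorem and Gauss--Kronecker Curvature]{Brendle's Theorem and the Gauss--Kronecker Curvature of Embedded Minimal Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

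\begin{document}

\begin{abstract}
Brendle's solution of the Lawson conjecture says that the Clifford torus is the only closed embedded minimal surface in $\Sp^3$ whose second fundamental form is everywhere nondegenerate. In this paper, we extend this theorem to every dimension $n\geq3$: a closed embedded minimal hypersurface of $\Sp^{n+1}$ with one positive and $n-1$ negative principal curvatures is a Clifford product $\Sp^1\times\Sp^{n-1}$. No symmetry is assumed, and no curvature function is assumed to be constant.

We also classify the closed embedded minimal hypersurfaces of $\Sp^4$ whose Gauss--Kronecker curvature does not change sign. They are exactly the isoparametric ones: the equator, the Clifford product, and the zero set of $\tr(X^3)$ in the unit sphere of traceless symmetric $3\times3$ matrices.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed minimal hypersurface of the unit sphere $\Sp^{n+1}\subset\R^{n+2}$. All hypersurfaces in this paper are connected. We write $\nu$ for a unit normal, $A=-d\nu$ for the shape operator, and $\lambda_1\geq\dots\geq\lambda_n$ for the principal curvatures. The \emph{Gauss--Kronecker curvature} is $K:=\det A$.

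When $n=2$ and $M$ is orientable, the Hopf differential shows that $M$ is a torus if and only if $K$ has no zero; see Almgren \cite{Almgren}. The Lawson conjecture, proved by Brendle, can therefore be put in the following form.

\begin{classical}[Brendle \cite{Brendle}]\label{thm:brendle}
A closed embedded minimal surface in $\Sp^3$ with $K\neq0$ everywhere is congruent to the Clifford torus.
\end{classical}

In higher dimensions, topology no longer controls the curvature. For example, Hsiang \cite{Hsiang} found embedded minimal three-spheres in $\Sp^4$ that are not equators. The hypothesis $K\neq0$ still makes sense, and one may ask whether it still forces rigidity. The results known to us impose an additional pointwise equation on $A$. In $\Sp^4$, de Almeida--Brito \cite{AB} treat constant $K$, and Chang \cite{Chang} treats constant $|A|$. In any dimension, embedded minimal hypersurfaces with a principal curvature of multiplicity $n-1$ are understood by the work of Otsuki \cite{Otsuki,Otsuki2}; see also Andrews--Huang--Li \cite{AHL}, who use Brendle's method. To our knowledge, the question was open without such an equation for every $n\geq3$.

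\subsection{Hypersurfaces with one positive principal curvature}
Let
$$
\mathcal C_n:=\Sp^1\bigl(\sqrt{1/n}\bigr)\times\Sp^{n-1}\bigl(\sqrt{(n-1)/n}\bigr)\subset\Sp^{n+1}.
$$
Our first result is the following.

\begin{theorem}\label{thm:main}
Let $n\geq3$, and let $M\subset\Sp^{n+1}$ be a closed embedded minimal hypersurface. Suppose that, for one choice of $\nu$,
\begin{equation}\label{eq:signature}
\lambda_1>0>\lambda_2\geq\dots\geq\lambda_n\quad\text{on }M.
\end{equation}
Then $M$ is congruent to $\mathcal C_n$.
\end{theorem}

A nondegenerate traceless symmetric $3\times3$ matrix satisfies \eqref{eq:signature} up to sign. Hence Theorem \ref{thm:brendle} extends to $\Sp^4$ with no change in its hypothesis.

\begin{corollary}\label{cor:four}
A closed embedded minimal hypersurface of $\Sp^4$ with $K\neq0$ everywhere is congruent to $\mathcal C_3$.
\end{corollary}

The condition $K\neq0$ means that the Gauss map is an immersion. In $\Sp^4$ it is also equivalent to $\operatorname{Ric}<2$, since $\operatorname{Ric}=2-A^2$.

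\begin{remark}
Embeddedness cannot be dropped: Otsuki's closed immersed rotational hypersurfaces \cite{Otsuki} satisfy \eqref{eq:signature}. For $n\geq4$, condition \eqref{eq:signature} cannot be weakened to $K\neq0$, because of the other Clifford products and the minimal isoparametric hypersurfaces with four or six principal curvatures. We do not classify those other signatures.
\end{remark}

\subsection{A classification in the four-sphere}
Our second result allows $K$ to vanish. Identify $\R^5$ with the space of traceless real symmetric $3\times3$ matrices, with norm $|X|^2=\tr(X^2)$. The minimal \emph{Cartan hypersurface} \cite{Cartan} is
$$
\mathcal H:=\{X\in\Sp^4:\tr(X^3)=0\}.
$$
Its principal curvatures are $\sqrt3,0,-\sqrt3$.

\begin{theorem}\label{thm:sign}
Let $M\subset\Sp^4$ be a closed embedded minimal hypersurface whose Gauss--Kronecker curvature does not change sign. Then $M$ is congruent to an equator, to $\mathcal C_3$, or to $\mathcal H$.
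\end{theorem}

Thus $\tr(A^3)=3K$ takes both signs on every closed embedded minimal hypersurface of $\Sp^4$ that is not isoparametric. The closed \emph{immersed} minimal hypersurfaces with $K\equiv0$ were described by de Almeida--Brito \cite{AB} and Ramanathan \cite{Ramanathan} in terms of unit normal bundles of minimal surfaces. Theorem \ref{thm:sign} shows that the only embedded ones are the equator and $\mathcal H$.

The proof of Theorem \ref{thm:main} compares two functions. The first is the curvature $k$ of the largest inscribed ball, whose use goes back to Andrews \cite{Andrews} and Brendle \cite{Brendle}. The second is $|K|^{1/n}$. Under \eqref{eq:signature}, we show that
$$
\Delta\log|K|^{1/n}\leq n-|A|^2\leq\Delta\log k.
$$
The left inequality is a spherical counterpart of a theorem of Lewy \cite{Lewy} and Gleason--Wolff \cite{GW} on Hessian determinants of harmonic functions. The right one holds because $\lambda_1$ dominates all other principal curvatures in absolute value. For Theorem \ref{thm:sign}, we prove a minimum principle for $K$ that remains valid at totally geodesic points. We then treat the case $K\equiv0$ through the great circles that rule $M$.

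Section \ref{sec:prelim} recalls the differential inequality for $k$. Section \ref{sec:main} proves Theorem \ref{thm:main}, and Section \ref{sec:sign} proves Theorem \ref{thm:sign}.

\section{Preliminary: the inscribed curvature}\label{sec:prelim}

A minimal hypersurface is real analytic. Its position vector $x$ and normal $\nu$ satisfy $\Delta x=-nx$ and $\Delta\nu=-|A|^2\nu$. At a given point we use an orthonormal basis $e_1,\dots,e_n$ of principal directions and write $h_{ijl}:=\ip{(\nabla_{e_l}A)e_i}{e_j}$. By the Codazzi equation, $h_{ijl}$ is symmetric in all indices, and $\sum_ih_{iil}=0$. Simons' identity \cite{Simons} is
\begin{equation}\label{eq:simons}
\Delta A=(n-|A|^2)A.
\end{equation}
A simple principal curvature $\lambda_i$ is smooth, and $\nabla_l\lambda_i=h_{iil}$. The second variation formula for a simple eigenvalue and \eqref{eq:simons} give
\begin{equation}\label{eq:eigenvalue}
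\Delta\lambda_i=(n-|A|^2)\lambda_i+2\sum_{j\neq i}\sum_l\frac{h_{ijl}^2}{\lambda_i-\lambda_j}.
\end{equation}

Let $M$ be closed and embedded, and set
$$
\kappa(x,y):=\frac{\ip{\nu(x)}y}{1-\ip xy},\qquad k(x):=\sup_{y\in M\setminus\{x\}}\kappa(x,y).
$$
If $y=\exp_x(te)$ with $|e|=1$, then $\kappa(x,y)=\ip{Ae}e+O(t)$ uniformly. Away from the diagonal, embeddedness keeps the denominator bounded below. Hence $k$ is finite and continuous, $k\geq\lambda_1$, and the supremum is attained wherever $k>\lambda_1$.

The next proposition is a stationary form of Brendle's inequality for the inscribed radius \cite{Brendle-radius}; see also \cite{ALM,Brendle}. We include a proof of the exact statement that we need.

\begin{proposition}\label{prop:barrier}
Let $M$ be as in Theorem \ref{thm:main}, and let $x_0\in M$. There is a smooth positive function $\uk$ near $x_0$ such that $\uk\leq k$, $\uk(x_0)=k(x_0)$, and, at $x_0$,
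\begin{equation}\label{eq:barrier}
\Delta\log\uk\geq n-|A|^2+\theta|\nabla\log\uk|^2,\qquad \theta:=\frac{\lambda_1+\lambda_n}{\lambda_1-\lambda_n}>0.
\end{equation}
\end{proposition}

\begin{proof}
We have $\theta>0$ because $\lambda_1+\lambda_n=-(\lambda_2+\dots+\lambda_{n-1})>0$. Write $k$ and $\nu$ for their values at $x_0$, and let $P:=kx_0+\nu$. By the definition of $k$,
\begin{equation}\label{eq:ball}
\ip Pz\leq k\quad\text{for all }z\in M.
\end{equation}

\emph{Case 1: $k=\lambda_1(x_0)$.}
Take $\uk:=\lambda_1$, which is smooth by \eqref{eq:signature}. Let $\gamma$ be the geodesic of $M$ with $\gamma(0)=x_0$ and $\gamma'(0)=e_1$. Since $\gamma''=-\gamma+\ip{A\gamma'}{\gamma'}\nu(\gamma)$, the nonnegative function $\psi(t):=k-\ip P{\gamma(t)}$ satisfies
$$
\psi(0)=\psi'(0)=\psi''(0)=0,\qquad\psi'''(0)=-h_{111}.
$$
Hence $\nabla_1\lambda_1=h_{111}=0$. Keeping only the terms with $l=1$ in \eqref{eq:eigenvalue}, we get
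$$
\Delta\log\lambda_1\geq n-|A|^2+\sum_{j>1}\frac{\lambda_1+\lambda_j}{\lambda_1-\lambda_j}(\nabla_j\log\lambda_1)^2.
$$
Each coefficient in the sum is at least $\theta$.

\medskip
\emph{Case 2: $k>\lambda_1(x_0)$.}
Choose $y_0\neq x_0$ with $\kappa(x_0,y_0)=k$. Equality holds in \eqref{eq:ball} at $x_0$ and $y_0$, so $P\perp T_{y_0}M$ and $P\perp x_0-y_0$. The reflection of $\R^{n+2}$ in $(x_0-y_0)^\perp$ therefore sends $x_0$ to $y_0$ and fixes $P$. It follows that it maps $T_{x_0}M=\{x_0,P\}^\perp$ onto $T_{y_0}M=\{y_0,P\}^\perp$.

Put $d:=1-\ip{x_0}{y_0}$ and $b_i:=\ip{e_i}{y_0}$. The reflected basis is $e_i'=e_i+b_i(x_0-y_0)/d$. Since $\ip\nu{y_0}=kd$,
$$
\ip{x_0}{e_i'}=b_i,\qquad\ip\nu{e_i'}=-kb_i,\qquad\ip{e_i}{e_i'}=1-b_i^2/d.
$$
For $x=\exp_{x_0}(\sum t_ie_i)$, define $y(x):=\exp_{y_0}(\sum t_ie_i')$ and $\uk(x):=\kappa(x,y(x))$. Then $\uk\leq k$ near $x_0$, with equality at $x_0$.

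Write $\uk=N/D$, where $N=\ip{\nu(x)}{y(x)}$ and $D=1-\ip x{y(x)}$. We differentiate along the coordinate geodesics and use minimality at both $x_0$ and $y_0$. At $x_0$ this gives
\begin{align*}
\nabla_iD&=-2b_i,&\Delta D&=-2nd+\frac2d\sum_ib_i^2,\\
\nabla_iN&=-(k+\lambda_i)b_i,&\Delta N&=-(n+|A|^2)kd+\frac2d\sum_i\lambda_ib_i^2.
\end{align*}
From $N=\uk D$ we obtain first $\nabla_i\uk=(k-\lambda_i)b_i/d$, and then
$$
\Delta\uk=(n-|A|^2)k+2\sum_i\frac{(\nabla_i\uk)^2}{k-\lambda_i}.
$$
Equivalently,
$$
\Delta\log\uk=n-|A|^2+\sum_i\frac{k+\lambda_i}{k-\lambda_i}(\nabla_i\log\uk)^2.
$$
Since $k>\lambda_1$ and $\lambda_i\geq\lambda_n$, with $\lambda_n<0$, each coefficient is again at least $\theta$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{An inequality for traceless matrices}
Wherever $K\neq0$, identity \eqref{eq:simons} gives
\begin{equation}\label{eq:logdet}
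\Delta\log|K|=n(n-|A|^2)-Q,\qquad Q:=\sum_{i,j,l}\frac{h_{ijl}^2}{\lambda_i\lambda_j}.
\end{equation}
The sign of $Q$ is an algebraic question, and the same question underlies the results on harmonic functions in \cite{GW,Lewy}. We give a direct proof.

\begin{lemma}\label{lem:matrix}
Let $n\geq3$. Suppose that $\sum_i\lambda_i=0$, that \eqref{eq:signature} holds, and that $h_{ijl}$ is symmetric and traceless. Then $Q\geq0$. If $n=3$, then
\begin{equation}\label{eq:squares}
Q=\sum_{l=1}^3\frac1{\lambda_l^2}\Bigl(\frac{\lambda_j}{\lambda_i}h_{iil}+\frac{\lambda_i}{\lambda_j}h_{jjl}\Bigr)^2,\quad\text{where }\{i,j,l\}=\{1,2,3\}.
\end{equation}
\end{lemma}

\begin{proof}
For distinct $i,j,l$, the total coefficient of $h_{ijl}^2$ in $Q$ is
$$
\frac{2(\lambda_i+\lambda_j+\lambda_l)}{\lambda_i\lambda_j\lambda_l}.
$$
This is nonnegative whether or not one of the indices is $1$, and it vanishes when $n=3$. The remaining terms add up to $\sum_lQ_l$, where
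$$
Q_l:=\sum_i\frac{h_{iil}^2}{\lambda_i^2}+2\sum_{i\neq l}\frac{h_{iil}^2}{\lambda_i\lambda_l}.
$$
Fix $l$. For $i\neq l$, set $t_i:=-\lambda_i/\lambda_l$ and $w_i:=h_{iil}/t_i$. Then $\sum t_i=1$ and $h_{lll}=-\sum t_iw_i$, so
\begin{equation}\label{eq:Ql}
\lambda_l^2Q_l=\Bigl(\sum t_iw_i\Bigr)^2+\sum(1-2t_i)w_i^2.
\end{equation}
When $n=3$, the right side is $(t_jw_i+t_iw_j)^2$. This proves \eqref{eq:squares}.

In general, \eqref{eq:Ql} is nonnegative if every $t_i\leq1/2$. Otherwise, let $t_m>1/2$ and $s:=1-t_m<1/2$. The other $t_i$ have sum $s$. They are all positive if $l=1$, and all negative if $l>1$. Since $t/(1-2t)$ is increasing for $t<1/2$, in both cases we have
$$
\sum_{i\neq m}\frac{t_i^2}{1-2t_i}\leq\sum_{i\neq m}\frac{t_is}{1-2s}=\frac{s^2}{1-2s}.
$$
Let $W:=\sum_{i\neq m}t_iw_i$. Cauchy--Schwarz gives $\sum_{i\neq m}(1-2t_i)w_i^2\geq(1-2s)W^2/s^2$. Therefore,
$$
\lambda_l^2Q_l\geq(t_mw_m+W)^2+(1-2t_m)w_m^2+\frac{1-2s}{s^2}W^2=\Bigl(sw_m+\frac{t_m}sW\Bigr)^2\geq0.\qedhere
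$$
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Let $\Phi:=|K|^{1/n}$. By \eqref{eq:logdet} and Lemma \ref{lem:matrix},
\begin{equation}\label{eq:Phi}
\Delta\log\Phi\leq n-|A|^2.
\end{equation}
By Proposition \ref{prop:barrier}, the continuous function $\log(k/\Phi)$ is touched from below at every point by a smooth function whose Laplacian at that point is nonnegative. It attains its maximum, so it is constant by Calabi's strong maximum principle \cite{Calabi}.

In particular, $k$ is smooth. At each $x_0$, the function $\log k-\log\uk$ has a local minimum. Thus \eqref{eq:barrier} and \eqref{eq:Phi} give
$$
n-|A|^2+\theta|\nabla\log k|^2\leq\Delta\log k=\Delta\log\Phi\leq n-|A|^2.
$$
Since $\theta>0$, the function $k$ is constant, and then $|A|^2\equiv n$. A closed minimal hypersurface with $|A|^2\equiv n$ is a Clifford product $\Sp^p(\sqrt{p/n})\times\Sp^{n-p}(\sqrt{(n-p)/n})$; see \cite{CDK,Lawson}. Condition \eqref{eq:signature} selects $\mathcal C_n$.\qed

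\section{Proof of Theorem \ref{thm:sign}}\label{sec:sign}

In this section, $M\subset\Sp^4$ is a closed embedded minimal hypersurface that is not an equator, and $Z:=\{A=0\}$.

\subsection{Auxiliary lemmas}

\begin{lemma}\label{lem:cutoff}
There are Lipschitz functions $\varphi_j:M\to[0,1]$, each vanishing near $Z$, such that $\varphi_j\to1$ almost everywhere and $\int_M|\nabla\varphi_j|^2\to0$.
\end{lemma}

\begin{proof}
The set $Z$ is compact and real analytic. Suppose that it contains a connected smooth surface. On that surface $\nu$ is a constant vector $\nu_0$, and $f(x):=\ip x{\nu_0}$ vanishes together with its gradient. Since $\Delta f=-3f$, uniqueness for the Cauchy problem gives $f\equiv0$, so $M$ is an equator. Hence $Z$ is a countable union of points and smooth arcs. Such a set has zero capacity in dimension three, and this is the assertion.
\end{proof}

The next lemma is an analogue of Lewy's minimum principle \cite{Lewy}. Inequality \eqref{eq:Phi} is not enough for this purpose, because it allows $K$ to vanish along a curve.

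\begin{lemma}\label{lem:minimum}
If $K\geq0$ on $M$, then either $K>0$ on $M$ or $K\equiv0$.
\end{lemma}

\begin{proof}
Assume that $K\not\equiv0$. Since $K\geq0$, we have $\lambda_1>0\geq\lambda_2\geq\lambda_3$ on $M\setminus Z$.

\medskip
\emph{Step 1. We have $K>0$ on $M\setminus Z$.}

Otherwise, $\mu:=-\lambda_2\geq0$ vanishes at a point of $M\setminus Z$. Near that point the principal curvatures are distinct, with $\lambda_2-\lambda_1=-\lambda_1-\mu$ and $\lambda_2-\lambda_3=\lambda_1-2\mu$. Thus \eqref{eq:eigenvalue} gives
$$
\Delta\lambda_2=\frac2{\lambda_1}\bigl(h_{223}^2-h_{221}^2+h_{332}^2-h_{112}^2\bigr)+O(\mu).
$$
Here $h_{22l}=-\nabla_l\mu$ and $h_{112}+h_{332}=\nabla_2\mu$. Hence $|\Delta\mu|\leq C(\mu+|\nabla\mu|)$. By Hopf's maximum principle, $\mu$ vanishes on an open set. Analyticity then gives $K\equiv0$, a contradiction.

\medskip
\emph{Step 2. On $M\setminus Z$, the smooth positive function $G:=K/\lambda_1^2$ satisfies}
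\begin{equation}\label{eq:G}
\Delta\log G\leq3-\tfrac15|\nabla\log G|^2.
\end{equation}

At a given point, write $\lambda_2=-p\lambda_1$ and $\lambda_3=-q\lambda_1$, where $p,q>0$ and $p+q=1$. We will not use the ordering of $p$ and $q$. Set
$$
(a,b,c,e):=\lambda_1^{-1}(h_{221},h_{331},h_{112},h_{332}).
$$
By \eqref{eq:squares}, $Q=S_1^2+S_2^2+S_3^2$, where
$$
S_1=\frac{qa}p+\frac{pb}q,\qquad S_2=\frac1p\Bigl(qc+\frac eq\Bigr).
$$
Dropping the terms with $h_{123}^2$ from \eqref{eq:eigenvalue}, we get $\Delta\log\lambda_1\geq3-|A|^2+D_1+D_2+D_3$, where
$$
D_1=\frac{2a^2}{1+p}+\frac{2b^2}{1+q}-(a+b)^2,\qquad D_2=\frac{qc^2}{1+p}.
$$
The quantities $S_3$ and $D_3$ are obtained from $S_2$ and $D_2$ by exchanging the indices $2$ and $3$. Together with \eqref{eq:logdet}, this gives
$$
\Delta\log G\leq3-|A|^2-\sum_{l=1}^3(S_l^2+2D_l).
$$
It remains to show that $(\nabla_l\log G)^2\leq5(S_l^2+2D_l)$ for each $l$. From $\nabla_l\log G=-h_{11l}/\lambda_1+h_{22l}/\lambda_2+h_{33l}/\lambda_3$, we find
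$$
\nabla_1\log G=-S_1,\qquad\nabla_2\log G=(q-p)S_2+2qc.
$$

For $l=1$, apply Cauchy--Schwarz to $a+b=(1-q^2)a+(1-p^2)b+pqS_1$. This yields
$$
(a+b)^2\leq\Bigl(\frac{2a^2}{1+p}+\frac{2b^2}{1+q}+\frac25S_1^2\Bigr)E,
$$
where
$$
E=\frac{(1+p)(1-q^2)^2+(1+q)(1-p^2)^2+5p^2q^2}2=1-\frac{pq}2+2p^2q^2.
$$
Since $pq\leq1/4$, we have $E\leq1$. Hence $D_1\geq-\frac25S_1^2$, and $S_1^2+2D_1\geq\frac15S_1^2$.

For $l=2$, Cauchy--Schwarz gives
$$
(\nabla_2\log G)^2\leq\bigl((q-p)^2+2q(1+p)\bigr)(S_2^2+2D_2)\leq3(S_2^2+2D_2).
$$
The case $l=3$ is symmetric. This proves \eqref{eq:G}.

\medskip
\emph{Step 3. The set $Z$ is empty.}

Multiply \eqref{eq:G} by $\varphi_j^2$ and integrate by parts. We obtain
$$
\frac15\int\varphi_j^2|\nabla\log G|^2\leq3\vol(M)+2\int\varphi_j|\nabla\varphi_j||\nabla\log G|,
$$
so $\nabla\log G\in L^2(M)$. Since $G\leq\lambda_1/4$, the function $g:=G^{1/5}$ extends continuously by zero to $Z$. The functions $\varphi_jg$ are bounded in $W^{1,2}(M)$, and hence $g\in W^{1,2}(M)$.

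By \eqref{eq:G}, we have $\Delta g\leq\frac35g$ on $M\setminus Z$. Testing this against $\varphi_j\psi$, with $\psi\geq0$ smooth, and letting $j\to\infty$, we see that it holds weakly on all of $M$. The weak Harnack inequality \cite[Theorem 8.18]{GT} now shows that $g>0$ everywhere.
\end{proof}

We turn to the case $K\equiv0$. The harmonic function in the next proof is familiar from the study of minimal submanifolds with nullity; see \cite{DKSV,HSV}.

\begin{lemma}\label{lem:ruled}
Suppose that $K\equiv0$, and denote the principal curvatures by $\lambda,0,-\lambda$. Then there is a Riemannian submersion $\pi:M\to\Sigma$ onto a closed surface with the following properties.
\begin{enumerate}
\item[(i)] It is a circle bundle whose fibers are great circles tangent to $\ker A$. Its Euler number $e$ satisfies $\area(\Sigma)=\pi|e|$.
\item[(ii)] The function $\lambda$ descends to $\Sigma$, the curvature of $\Sigma$ is $4-\lambda^2$, and $\Delta\log\lambda=6-2\lambda^2$ where $\lambda>0$.
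\end{enumerate}
\end{lemma}

For nonorientable $\Sigma$, the number $e$ is half the Euler number of the pullback to the orientation cover.

\begin{proof}
\emph{Step 1. The geometry of $\ker A$ on $M\setminus Z$.}

In this proof, we label a local principal frame so that $Ae_1=\lambda e_1$, $Ae_2=-\lambda e_2$, and $\xi:=e_3$ spans $\ker A$. Let $u:=\xi(\log\lambda)$ and $v:=h_{123}/\lambda$. The identity $h_{3jl}=-\ip{Ae_j}{e_j}\ip{\nabla_{e_l}\xi}{e_j}$, for $j=1,2$, gives
\begin{equation}\label{eq:xi}
\nabla_\xi\xi=0,\qquad\nabla_{e_1}\xi=-ue_1+ve_2,\qquad\nabla_{e_2}\xi=-ve_1-ue_2.
\end{equation}
Thus the integral curves of $\xi$ are great circles. Regard $\xi^\perp$ as a complex line with $ie_1=e_2$. Then $\nabla\xi$ acts on it as multiplication by $\beta:=-u+iv$.

The Gauss equation gives $R(X,\xi)\xi=X$ for $X\perp\xi$, and $R(e_1,e_2)\xi=0$. These identities read
$$
\xi\beta=-\beta^2-1,\qquad e_2\beta=ie_1\beta.
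$$
In real form,
\begin{equation}\label{eq:uv}
\xi u=u^2-v^2+1,\quad\xi v=2uv,\quad e_1v=e_2u,\quad e_2v=-e_1u.
\end{equation}
Along an integral curve, $\beta=w'/w$ with $w(t)=\cos t+\beta(0)\sin t$, and $\lambda|w|$ is constant. Since $w$ is bounded, the curve never reaches $Z$. Since $\lambda$ is bounded, $w$ has no zero. Hence $v\neq0$.

Orient the frame by $e_1\times e_2=\xi$. By \eqref{eq:xi}, $\operatorname{div}\xi=-2u$ and $\operatorname{curl}\xi=2v\xi$. By \eqref{eq:uv}, $\nabla v=2uv\,\xi-\xi\times\nabla u$. Therefore,
$$
\Delta v=\xi(2uv)-4u^2v-2v\,\xi u=0.
$$
The function $f:=\log|v|$ does not depend on the frame, and $\Delta f=-|\nabla f|^2$ on $M\setminus Z$. Multiplying by $\varphi_j^2$ gives $\int\varphi_j^2|\nabla f|^2\leq4\int|\nabla\varphi_j|^2\to0$. So $v$ is locally constant, and \eqref{eq:uv} yields $u=0$ and $v^2=1$. By \eqref{eq:xi}, $\xi$ is a Killing field.

Finally, $h_{121}=e_2\lambda$, $h_{122}=-e_1\lambda$, $h_{123}^2=\lambda^2$, and $h_{131}=h_{133}=0$. Thus \eqref{eq:eigenvalue} becomes $\Delta\log\lambda=6-2\lambda^2$.

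\medskip
\emph{Step 2. The fibration.}

By Nomizu's theorem \cite{Nomizu}, a local Killing field on a simply connected real analytic Riemannian manifold extends globally. Apply this in a small ball about a point of $Z$. By analyticity, the extension of $\xi$ has unit length and lies in $\ker A$. Hence $\pm\xi$ extends to all of $M$, and its orbits are great circles.

Since $M$ is embedded, each orbit has least period $2\pi$. So the flow of $\xi$ is a free isometric circle action, on $M$ or on the double cover where the sign of $\xi$ is defined. The space of orbits in $M$ is a closed surface $\Sigma$, and $\pi$ is a Riemannian submersion. The connection form $\xi^\flat$ has curvature $d\xi^\flat(e_1,e_2)=2v=\pm2$, which gives (i). O'Neill's formula shows that the curvature of $\Sigma$ is $(1-\lambda^2)+3$. The fibers are geodesics, so the Laplacians of $M$ and $\Sigma$ agree on functions constant along fibers. This gives (ii).
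\end{proof}

\subsection{Proof of Theorem \ref{thm:sign}}
We use two published results.
\begin{enumerate}
\item[(a)] (Crisp--Hillman \cite{CH}.) Suppose that an orientable circle bundle with Euler number $e$ over a closed surface embeds smoothly in $\Sp^4$. If the base is orientable, then $|e|\leq1$. If the base is $\RP^2$, then $|e|=2$.
\item[(b)] (Li--Yau \cite{LY}.) A minimal immersion of $\RP^2$ into a unit sphere has area at least $6\pi$, with equality only for the Veronese surface.
\end{enumerate}

Reversing $\nu$ if necessary, we may assume that $K\geq0$. If $K\not\equiv0$, then Lemma \ref{lem:minimum} and Corollary \ref{cor:four} show that $M$ is congruent to $\mathcal C_3$. So assume that $K\equiv0$, and let $\pi:M\to\Sigma$ be given by Lemma \ref{lem:ruled}.

\medskip
\emph{Step 1. The surface $\Sigma$ is $\RP^2$.}

If $\Sigma$ is orientable, then (a) gives $\vol(M)=2\pi\area(\Sigma)\leq2\pi^2=\vol(\Sp^3)$. The monotonicity formula for the cone over $M$ then forces $M$ to be an equator, which we have excluded.

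Suppose that $\Sigma$ is nonorientable and is not $\RP^2$. Then it contains two disjoint one-sided simple closed curves $\gamma_1,\gamma_2$. For $p\in\Sigma$, let $N_p\subset\R^5$ be the plane spanned by $\pi^{-1}(p)$. Since $M$ is orientable, the bundle $N$ is nonorientable over each $\gamma_i$. Distinct fibers are disjoint, so $N_p\cap N_q=\{0\}$ for $p\neq q$.

Hence $N_p\oplus N_q$ is a rank four subbundle of the trivial bundle $\R^5$ over the torus $\gamma_1\times\gamma_2$. Let $L$ be its orthogonal complement, and let $a_i$ generate $H^1(\gamma_i;\mathbb Z_2)$. The Whitney product formula gives
$$
(1+a_1)(1+a_2)(1+w_1(L))=1.
$$
In degree one, this says $w_1(L)=a_1+a_2$. In degree two, it then says $a_1a_2=0$, which is false on the torus.

\medskip
\emph{Step 2. Completion of the proof.}

By (a) and Lemma \ref{lem:ruled}, $\area(\Sigma)=2\pi$. The Gauss--Bonnet theorem gives $\int_\Sigma(4-\lambda^2)=2\pi$, so $\int_\Sigma\lambda^2=6\pi$.

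The normal $\nu$ is constant on fibers. It descends to a map $\nu:\Sigma\to\Sp^4$ with $|d\nu(X)|=\lambda|X|$ and $\Delta\nu=-2\lambda^2\nu$. This is a branched minimal immersion of area $6\pi$. Let $m$ be its total branching order. Each branch point of order $j$ contributes a mass $2\pi j$ to $\Delta\log\lambda$, so Lemma \ref{lem:ruled}(ii) yields
$$
2\pi m=\int_\Sigma(2\lambda^2-6)=0.
$$
Thus $\nu$ is an immersion. By (b), after a rotation its image is the Veronese surface
$$
\bigl\{(3\omega\otimes\omega-I)/\sqrt6:\omega\in\Sp^2\bigr\}.
$$
Each point of $\pi^{-1}(p)$ is orthogonal to $\nu(p)$ and to $d\nu(T_p\Sigma)$. So $\pi^{-1}(p)$ is the unit normal circle of this surface at $\nu(p)$. At the point determined by $\omega$, the normal plane consists of the traceless symmetric matrices $X$ with $X\omega=0$. Therefore $M=\{X\in\Sp^4:\det X=0\}$. Since $\tr(X^3)=3\det X$ for traceless $3\times3$ matrices, $M=\mathcal H$.\qed

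\end{document}
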